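\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ve}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Asymptotic behaviour for the Heat Equation\\ on periodic manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In hyperbolic space, heat escapes to infinity as a one-dimensional Gaussian wave. We show that this shape does not depend on curvature, radial symmetry or explicit formulas. On every Riemannian manifold with a cocompact group of isometries, $t\,\partial_t^2\log p_t$ converges in mean to a constant $-\kappa\le0$. If $\kappa>0$, every integrable solution of the Heat Equation is asymptotic in $L^1$, on a set that carries its mass, to the Green potential of the data times a Gaussian in $F-t$, where $\Delta F=1$. We characterize this case. It includes all homogeneous manifolds with a spectral gap. It also includes, for every metric, the normal covers of closed manifolds whose deck group is nonamenable and linear or has a non-elementary action on a Gromov hyperbolic space. Finally, $2\kappa$ is at most the entropy, with equality in negative curvature only for symmetric spaces.
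\end{abstract}

\noindent {\it 2020 Mathematics Subject Classification}: 35K08, 35B40, 58J35, 58J65, 60B15.

\noindent {\it Keywords and phrases}: Heat equation, covering manifolds, homogeneous spaces, asymptotic behaviour, Fisher information.

\section{Introduction}\label{sec.intro}

We are concerned with the large-time shape of the solutions of $\partial_tu=\Delta u$ with data $u_0\in L^1(M)$, where $M$ is a connected complete Riemannian manifold. In $\re^n$ every such solution approaches in $L^1$ a multiple of the Gaussian kernel. V\'azquez \cite{Vaz} showed that in $\Hn$ convergence to a multiple of the heat kernel $p_t$ holds for radial data and can fail otherwise. He also identified the shape of the kernel.

\begin{theorem}[\cite{Vaz}]\label{thm.vaz}
Let $p_t(r)$ be the heat kernel of $\Hn$, $n\ge2$, at distance $r$, and let $\omega_n=|\mathbb S^{n-1}|$. Then
$$
\int_0^\infty\Big|\omega_n(\sinh r)^{n-1}p_t(r)-\frac{e^{-(r-(n-1)t)^2/4t}}{\sqrt{4\pi t}}\Big|\,dr\to0\quad\mbox{as }t\to\infty .
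$$
\end{theorem}

Thus the heat travels along the \emph{mass line} $r=(n-1)t$ as a Gaussian of width $\sqrt t$. V\'azquez asked what becomes of this analysis on symmetric spaces, on Damek--Ricci spaces and in variable curvature. Symmetric spaces were treated by Anker, Papageorgiou and Zhang \cite{APZ}, see also \cite{NRS}. For non-radial data the mass has to be replaced by a function, as shown by Papageorgiou \cite{Pap} and, in $\Hn$, by Ca\~nizo, G\'arriz and Mar\'in \cite{CGM}. These works use spherical analysis or the explicit geometry of $\Hn$. On universal covers of closed negatively curved manifolds, Ledrappier \cite{L95} proved central limit theorems, and Ledrappier and Lim \cite{LL} found the asymptotics of $p_t(x,y)$ for fixed $x,y$. Neither result describes the solution in $L^1$. On trees there are the saddle-point asymptotics of Lalley \cite{Lal}.

In this paper we only assume that $M$ is \emph{periodic}: there are a group $\Gamma$ of isometries and a compact set $K$ with $\Gamma K=M$. This covers all homogeneous manifolds and all normal covers of closed manifolds. No formula for the kernel is available in this generality. Our first result says that it is nevertheless always Gaussian \emph{in the time variable}.

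\begin{theorem}\label{thm.A}
For every periodic manifold there is a constant $\kappa\ge0$ such that, uniformly in $x$,
\begin{equation}\label{eq.concave}
\int_M\big|t\,\partial_t^2\log p_t(x,y)+\kappa\big|\,p_t(x,y)\,dy\to0\quad\mbox{as }t\to\infty .
\end{equation}
Moreover, for all $x\in M$ and $s,a\in\re$,
\begin{align}
\|p_{t+s\sqrt t}(x,\cdot)-p_t(x,\cdot)\|_1&\to2\operatorname{erf}\big(|s|\sqrt{\kappa/8}\,\big),\label{eq.erf}\\
\sqrt t\,\|p_{t+a}(x,\cdot)-p_t(x,\cdot)\|_1&\to|a|\sqrt{2\kappa/\pi}.\label{eq.delay}
\end{align}
\end{theorem}

We have $\kappa=0$ in $\re^n$ and $\kappa=(n-1)^2/2$ in $\Hn$. The proof occupies Sections \ref{sec.info} and \ref{sec.time}.

Fix $o\in M$. We say that $M$ \emph{has a mass line} if there is a Borel function $f$, of any kind, such that
\begin{equation}\label{eq.massline}
\lim_{A\to\infty}\ \sup_{t\ge1}\int_{\{|f-t|>A\sqrt t\}}p_t(o,y)\,dy=0 .
\end{equation}
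Our main result says that this rough information already forces a complete analogue of Theorem \ref{thm.vaz}, for all data. We write $G=\int_0^\infty p_t\,dt$ for the Green function and $Gu_0$ for the Green potential of $u_0$.

\begin{theorem}\label{thm.B}
A periodic manifold has a mass line if and only if $\kappa>0$. In that case $M$ is transient, and there is a smooth function $F$ with $\Delta F=1$ and the following property. Put
$$
\gamma_t(y)=\sqrt{\frac{\kappa}{2\pi t}}\;\exp\Big(-\frac{\kappa\,(F(y)-t)^2}{2t}\Big).
$$
For every $u_0\in L^1(M)$ there are sets $\Omega_t\subset M$ such that the solution satisfies
\begin{equation}\label{eq.main}
\big\|u(\cdot,t)-\mathbf 1_{\Omega_t}\,\gamma_t\,Gu_0\big\|_{L^1(M)}\to0\quad\mbox{as }t\to\infty .
\end{equation}
If $u_0$ has compact support or is a Dirac mass, one may take $\Omega_t=B(o,Rt)$ for any $R$ larger than the speed of Brownian motion.
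\end{theorem}

The large-time problem is thereby reduced to two elliptic equations, $-\Delta(Gu_0)=u_0$ and $\Delta F=1$, and one number. In $\Hn$ we have $\omega_n(\sinh r)^{n-1}G\to1/(n-1)$ as $r\to\infty$, and a radial solution of $\Delta F=1$ is $r/(n-1)+O(1)$. With this $F$, formula \eqref{eq.main} for a Dirac mass is Theorem \ref{thm.vaz}. In general $F$ is constructed in Section \ref{sec.phase}, and \eqref{eq.main} is proved in Section \ref{sec.conv}.

In Section \ref{sec.ex} we show that the hypothesis holds very widely. Let $\lambda_0$ be the bottom of the spectrum of $-\Delta$.

\begin{theorem}\label{thm.C}
We have $\kappa>0$ in each of the following cases.

{\rm (a)} $M$ is homogeneous and $\lambda_0>0$.

{\rm (b)} $M$ is a normal cover of a closed manifold, and the deck group has a linear representation, over some field, whose image is not virtually solvable.

{\rm (c)} $M$ is a normal cover of a closed manifold, and the deck group acts isometrically on a Gromov hyperbolic space with two independent loxodromic elements.
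\end{theorem}

Case (a) contains the symmetric spaces of noncompact type and the Damek--Ricci spaces. Case (c) contains the universal covers of closed negatively curved manifolds. Note that (b) and (c) put no condition on the metric.

The wave is narrower when $\kappa$ is larger, and Section \ref{sec.ext} shows that the classical spaces are extremal in this respect. Let $H(t)=-\int p_t\log p_t(o,y)\,dy$ and $h=\liminf_{t\to\infty}H(t)/t$. For covers, $h$ is the entropy of Kaimanovich \cite{Kai}.

\begin{theorem}\label{thm.D}
Every periodic manifold satisfies $2\kappa\le h$. Let in addition $M$ be the universal cover of a closed manifold of dimension $n\ge2$.

{\rm (a)} If the sectional curvature is negative, then $2\kappa=h$ if and only if $M$ is symmetric.

{\rm (b)} If $\mathrm{Ric}\ge-(n-1)$, then $\kappa\le(n-1)^2/2$, with equality if and only if $M=\Hn$.
\end{theorem}

\noindent{\sc Comments.} The method is to regard $t$ as an unknown parameter, to be estimated from the position of a Brownian particle. The normalized Fisher information is subadditive, like the entropy in \cite{Kai}, and $\kappa$ is its growth rate. Several tools are borrowed. Lemma \ref{lem.id} consists of the missing-data identities of Fisher and Louis \cite{Lou}. Proposition \ref{prop.lan} is a statement of local asymptotic normality in the sense of Le Cam, whose preservation under loss of information is studied in \cite{LCY}. Monotonicity of Fisher information is a known route to Gaussian limits \cite{Bar}. In negative curvature, functions of constant Laplacian were obtained from Busemann functions in \cite{L95}.

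The letters $C,c$ denote positive constants that may change from line to line.

\section{Preliminaries}\label{sec.prelim}

\noindent{\bf Heat kernel bounds.} From now on $M$ is periodic. We take for $K$ a closed ball around $o$, so large that countably many of its translates cover $M$. We fix a Borel map $g:M\to\Gamma$ with countable range such that $x\in g(x)K$. Since $M$ has bounded geometry, the following facts are standard \cite{CLY,Dav,LY}. First, $\int p_t(x,y)\,dy=1$. Next, for $t$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{eq.gauss}
|\partial_t^kp_t(x,y)|\le Ce^{-c\,d(x,y)^2},\qquad k=0,1,2 .
\end{equation}
Finally, the Li--Yau Harnack inequality gives for each $\rho\ge1$ a constant $C_\rho$ with
\begin{equation}\label{eq.harnack}
p_s(x,y)\le C_\rho\,p_t(x',y)\quad\mbox{if}\quad s\ge\rho^{-1},\quad \rho^{-1}\le t-s\le\rho,\quad d(x,x')\le\rho .
\end{equation}
In particular there is $c_0\in(0,1)$ such that
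\begin{equation}\label{eq.doeblin}
c_0\,p_1(g(x)o,y)\le p_2(x,y)\qquad\mbox{for all }x,y .
\end{equation}

We write $P_t=e^{t\Delta}$. Brownian motion with generator $\Delta$ is denoted by $X_t$, its filtration by $\cF_t$, and its law when started at $x$ by $\PP_x$.

\medskip
\noindent{\bf Time derivatives.} Define
$$
Z_t=t\,\partial_t\log p_t,\qquad W_t=t^2\,\partial_t^2\log p_t,\qquad V_t(x)=\int Z_t(x,y)^2\,p_t(x,y)\,dy .
$$
These functions are $\Gamma$-invariant. For $s<t$ we abbreviate $Z_{s,t}=Z_{t-s}(X_s,X_t)$ and $W_{s,t}=W_{t-s}(X_s,X_t)$.

If $0\le f\le A$ and $|f''|\le A$ on $[t-a,t+a]$, Taylor's formula with step $\pm a\sqrt{f(t)/A}$ gives $f'(t)^2\le C_aAf(t)$. Hence \eqref{eq.gauss} implies, locally uniformly in $t>0$,
\begin{equation}\label{eq.ZW}
(Z_t^2+|W_t|)\,p_t(x,y)\le Ce^{-c\,d(x,y)^2}.
\end{equation}
So $V_t^*=\sup_xV_t(x)$ is locally bounded on $(0,\infty)$. Differentiating the conservation of mass, we get
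\begin{equation}\label{eq.means}
\int Z_t\,p_t(x,y)\,dy=0,\qquad\int W_t\,p_t(x,y)\,dy=-V_t(x).
\end{equation}

\noindent{\bf Averages of invariant functions.} Let $\varphi$ be a bounded $\Gamma$-invariant Borel function. By \eqref{eq.doeblin}, $\operatorname{osc}P_2\varphi\le(1-c_0)\operatorname{osc}\varphi$. Therefore there is a number $\langle\varphi\rangle$, between $\inf\varphi$ and $\sup\varphi$, with
\begin{equation}\label{eq.mix}
\|P_t\varphi-\langle\varphi\rangle\|_\infty\le Ce^{-ct}\|\varphi\|_\infty .
\end{equation}
It follows that for fixed $a>0$
\begin{equation}\label{eq.lln}
\sup_x\,\E_x\Big|\frac1N\sum_{j=1}^NW_{(j-1)a,\,ja}+\langle V_a\rangle\Big|\to0\quad\mbox{as }N\to\infty .
\end{equation}
Indeed, replacing $W_a$ by the bounded invariant function $\psi=W_a\mathbf 1_{\{d\le\rho\}}$ causes an error in mean that is uniformly small for large $\rho$, by \eqref{eq.ZW}. Put $\bar\psi(x)=\int\psi\,p_a(x,y)\,dy$. For $i<j$, the conditional expectation of the $j$-th truncated term given $\cF_{ia}$ is within $Ce^{-c(j-i)}$ of $\langle\bar\psi\rangle$. So the truncated averages tend to $\langle\bar\psi\rangle$ in $L^2$, and \eqref{eq.means} gives \eqref{eq.lln}.

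\medskip
\noindent{\bf Speed.} There is $\ell\ge0$ such that $d(o,X_t)/t\to\ell$, almost surely and in mean, under every $\PP_x$. We recall the reason. By \eqref{eq.mix}, $A\mapsto\langle\PP_{\cdot}(A)\rangle$ is a shift-invariant probability on the $\Gamma$-invariant events. If $A$ is also shift-invariant, then $\PP_x(A)$ is constant by \eqref{eq.mix}, and it equals $0$ or $1$ by martingale convergence. So Kingman's theorem applies at integer times. The displacements during unit time intervals have uniform Gaussian tails, which gives the rest.

\section{Fisher information and concavity in time}\label{sec.info}

\begin{lemma}\label{lem.id}
Let $0=t_0<\dots<t_N=t$ and $S=\sum_jZ_{t_{j-1},t_j}$. Then
\begin{align}
Z_{0,t}&=\E_x[\,S\mid X_t],\label{eq.id1}\\
W_{0,t}&=\E_x\Big[\sum_jW_{t_{j-1},t_j}+(S-Z_{0,t})^2\Bigm| X_t\Big],\label{eq.id2}\\
\E_x(S-Z_{0,t})^2&=\sum_jP_{t_{j-1}}V_{t_j-t_{j-1}}(x)-V_t(x).\label{eq.id3}
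\end{align}
\end{lemma}

\begin{proof}
Write $p_{\theta t}$ as the composition of the kernels $p_{\theta(t_j-t_{j-1})}$ and differentiate at $\theta=1$, which \eqref{eq.gauss} allows. The first derivative gives \eqref{eq.id1}. The second gives $W_{0,t}+Z_{0,t}^2=\E_x[\sum_jW_{t_{j-1},t_j}+S^2\mid X_t]$, which is \eqref{eq.id2}. By \eqref{eq.means} the terms of $S$ are martingale differences, so \eqref{eq.id3} follows from \eqref{eq.id1} and Pythagoras' theorem.
\end{proof}

By \eqref{eq.id3} we have $V^*_{s+t}\le V^*_s+V^*_t$. We may therefore define
$$
\kappa=\lim_{t\to\infty}\frac{V_t^*}t=\inf_{t>0}\frac{V_t^*}t,\qquad \delta(t)=V_t^*-\kappa t .
$$
Thus $0\le\delta(t)=o(t)$. Note that $\kappa$ does not depend on the choice of $\Gamma$ or $o$.

\begin{proposition}\label{prop.V}
We have $V_t(x)/t\to\kappa$ uniformly in $x$. Consequently, uniformly in $x$ and in $1\le s\le t-1$,
\begin{equation}\label{eq.add}
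\E_x\big|Z_{0,s}+Z_{s,t}-Z_{0,t}\big|^2=o(t).
\end{equation}
\end{proposition}

\begin{proof}
For each $t$ choose $x\in K$ with $V_{t+2}(x)\ge V^*_{t+2}-1$, and put $Y=Z_{t+2}(x,\cdot)$. By \eqref{eq.id3},
$$
\E_x|Z_{0,2}+Z_{2,t+2}-Y(X_{t+2})|^2+P_2(V_t^*-V_t)(x)=V_2(x)+V_t^*-V_{t+2}(x)=o(t).
$$
Both terms on the left are nonnegative. For $x'\in K$ we have $p_1(x',\cdot)\le Cp_2(x,\cdot)$. Hence, uniformly in $x'\in K$,
$$
\E_{x'}|Z_{1,t+1}-Y(X_{t+1})|^2=o(t),\qquad P_1V_t(x')=V_t^*-o(t).
$$
By \eqref{eq.id1}, $Z_{0,t+1}$ is the best approximation in $L^2(\PP_{x'})$ of $Z_{0,1}+Z_{1,t+1}$ by a function of $X_{t+1}$. Its mean square error is therefore $o(t)$, and \eqref{eq.id3} gives
$$
V_{t+1}(x')=V_1(x')+P_1V_t(x')-o(t)=\kappa t+o(t).
$$
The first claim follows by invariance, and \eqref{eq.add} is then a consequence of \eqref{eq.id3}.
\end{proof}

\begin{proof}[Proof of \eqref{eq.concave}]
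Fix $a>0$. Divide $[0,t]$ into intervals of length $a$ and a last one of length in $[a,2a)$. In \eqref{eq.id2} we control the sum by \eqref{eq.lln} and the square by \eqref{eq.id3}. The result is
$$
\limsup_{t\to\infty}\,\sup_x\,\E_x\Big|\frac{W_{0,t}}t+\kappa\Big|\le\Big|\frac{\langle V_a\rangle}a-\kappa\Big|+\frac{\delta(a)}a .
$$
The right-hand side tends to zero as $a\to\infty$, by Proposition \ref{prop.V}.
\end{proof}

\section{The 1D Gaussian in the time variable}\label{sec.time}

We now integrate \eqref{eq.concave} twice in time. Fix $x$ and put
$$
q_s(y)=p_{t+s\sqrt t}(x,y),\qquad\zeta(y)=\partial_s\log q_s(y)\big|_{s=0}=Z_t(x,y)/\sqrt t .
$$
Functions of $y$ are viewed as random variables under the probability $q_0\,dy$. We write $o_P(1)$ for a quantity that tends to zero in probability as $t\to\infty$.

\begin{proposition}\label{prop.lan}
For every $L>0$,
\begin{gather}
\sup_{|s|\le L}\Big|\log\frac{q_s}{q_0}-s\zeta+\frac{\kappa s^2}2\Big|=o_P(1),\label{eq.lan}\\
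\lim_{A\to\infty}\ \limsup_{t\to\infty}\ \sup_{|s|\le L}\int_{\{q_s>Aq_0\}}q_s\,dy=0 .\label{eq.ui}
\end{gather}
Moreover, $\zeta$ converges in law to a centred normal variable of variance $\kappa$.
\end{proposition}

\begin{proof}
(i) By \eqref{eq.concave} and Proposition \ref{prop.V}, uniformly for $|s|\le L$ and large $t$,
$$
\int|\partial_s^2\log q_s+\kappa|\,q_s\,dy=o(1),\qquad\int(\partial_s\log q_s)^2q_s\,dy\le C .
$$
Let $|\sigma|\le L$ and $A\ge1$. Put $b=\exp(-2L(A+1)-2\kappa L^2-1)$ and take $0<\eta<b$. Call $y$ \emph{good} if
$$
|\partial_s\log q_\sigma(y)|\le A,\qquad\int_{-L}^L|\partial_s^2\log q_s(y)+\kappa|\,q_s(y)\,ds\le\eta\,q_\sigma(y).
$$
The other points have $q_\sigma$-measure at most $C/A^2+o(1)/\eta$, uniformly in $\sigma$.

Let $y$ be good, and let $I\subset[-L,L]$ be the largest interval containing $\sigma$ on which $q_s(y)\ge b\,q_\sigma(y)$. For $s\in I$,
\begin{equation}\label{eq.boot}
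|\partial_s\log q_s-\partial_s\log q_\sigma+\kappa(s-\sigma)|\le\eta/b\le1 .
\end{equation}
Integrating, we get $q_s\ge e\,b\,q_\sigma$ on $I$. By continuity $I=[-L,L]$.

(ii) Take $\sigma=0$. By \eqref{eq.boot}, the supremum in \eqref{eq.lan} is at most $L\eta/b$ at good points. Choosing first $A$ large and then $\eta$ small proves \eqref{eq.lan}. For general $\sigma$ we have $q_\sigma\le q_0/b$ at good points, which proves \eqref{eq.ui}.

(iii) The variables $\zeta$ are bounded in $L^2$. Let $\zeta_\infty$ be a limit in law along a sequence of times. The ratio $q_s/q_0$ has mean one and is asymptotically uniformly integrable by \eqref{eq.ui}. Hence \eqref{eq.lan} gives $\E\exp(s\zeta_\infty-\kappa s^2/2)=1$ for all real $s$. This identifies the law of $\zeta_\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm.A}]
By the proposition,
$$
\|q_s-q_0\|_1\to\E\big|e^{s\zeta_\infty-\kappa s^2/2}-1\big| .
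$$
This is the $L^1$ distance between two normal densities of variance one whose means differ by $s\sqrt\kappa$, which gives \eqref{eq.erf}. Also $\sqrt t\,\|\partial_tp_t\|_1=\int|\zeta|q_0\to\sqrt{2\kappa/\pi}$, while $\|\partial_t^2p_t\|_1\le t^{-2}\E_x(|W_{0,t}|+Z_{0,t}^2)=O(1/t)$. Taylor's formula gives \eqref{eq.delay}.
\end{proof}

\begin{corollary}\label{cor.line}
If $M$ has a mass line, then $\kappa>0$.
\end{corollary}

\begin{proof}
Choose $A$ so that the integrals in \eqref{eq.massline} are at most $1/4$, and let $t'=t+3A\sqrt t$. For large $t$ the sets $\{|f-t|\le A\sqrt t\}$ and $\{|f-t'|\le A\sqrt{t'}\}$ are disjoint. So $\|p_{t'}(o,\cdot)-p_t(o,\cdot)\|_1\ge1$, and \eqref{eq.erf} excludes $\kappa=0$.
\end{proof}

\section{The phase function. Mass escape}\label{sec.phase}

In this section and the next we assume that $\kappa>0$. Proposition \ref{prop.lan} shows that a typical point $y$ sees a Gaussian pulse, centred at the time $t+Z_t(x,y)/\kappa$. We now prove that, up to $o(\sqrt t)$, this time is a function of $y$ alone.

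\subsection{Construction of $F$}

\begin{theorem}\label{thm.F}
There is $F\in C^\infty(M)$ with $\Delta F=1$ such that $(F(X_t)-t)_{t\ge1}$ is a square integrable martingale under every $\PP_x$ and, locally uniformly in $x$,
\begin{equation}\label{eq.eff}
\E_x\big|\kappa\,(F(X_t)-t)-Z_{0,t}\big|^2=o(t).
\end{equation}
\end{theorem}

\begin{proof}
(i) {\it Approximate solutions.} For large $T$ and $0<s<T$ put
$$
v_T(y,s)=\int p_{T-s}(y,z)\,Z_T(o,z)\,dz .
$$
By \eqref{eq.harnack} and interior estimates, $p_{T-s}(y,\cdot)$ and its derivatives in $(y,s)$ are bounded by multiples of $p_T(o,\cdot)$, locally uniformly in $(y,s)$. Hence $v_T$ is smooth, $\partial_sv_T+\Delta v_T=0$, and
$$
v_T(X_s,s)=\E_o[Z_{0,T}\mid\cF_s],\qquad\Delta v_T(X_s,s)=\frac{\E_o[Z_{0,T}Z_{s,T}\mid\cF_s]}{T-s}.
$$
Write $Z_{0,T}=Z_{0,s}+Z_{s,T}+U$. Since $\E_o[Z_{s,T}\mid\cF_s]=0$, the last numerator equals $V_{T-s}(X_s)+\E_o[UZ_{s,T}\mid\cF_s]$. The second term has $L^2$ norm at most $(V^*_{T-s}\,\E_oU^2)^{1/2}$, which is $o(T)$ by \eqref{eq.add}. With Proposition \ref{prop.V} we get
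\begin{equation}\label{eq.lap}
\sup_{1\le s\le3T/4}\E_o|\Delta v_T(X_s,s)-\kappa|^2\to0\quad\mbox{as }T\to\infty .
\end{equation}

(ii) {\it Their increments.} Fix $t>0$ and let
$$
D_s=v_T(X_{s+t},s+t)-v_T(X_s,s)-Z_{s,s+t}.
$$
For $r\in[1,1+t)$ consider the partition $0<r<r+t<\dots<r+Nt<T$ whose last interval has length in $[1,1+t)$. Let $S$ be its sum as in Lemma \ref{lem.id}. The variables $D_{r+jt}$, $0\le j<N$, are increments of the martingale $\E_o[Z_{0,T}-S\mid\cF_s]$ over disjoint intervals. By \eqref{eq.id3},
$$
\sum_{j<N}\E_oD_{r+jt}^2\le C_t+\frac Tt\,V_t^*-V_T(o)=\frac Tt\,\delta(t)+o(T).
$$
We integrate in $r$ and obtain, for fixed $t$ and $T\to\infty$,
\begin{equation}\label{eq.incr}
\int_1^{T-t-1}\E_oD_s^2\,ds\le T\delta(t)+o(T).
\end{equation}

(iii) {\it Translation back to the origin.} For $0\le r\le T/8$ put
$$
w_T(y,r)=\frac2T\int_0^{T/2}\E_o\,v_T\big(g(X_s)y,\ s+2+r\big)\,ds .
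$$
By \eqref{eq.doeblin}, every Borel function $\Phi\ge0$ satisfies
$$
c_0\int p_1(o,y)\,\E_o\Phi(g(X_s)y)\,dy\le\E_o\Phi(X_{s+2}).
$$
We use this three times, together with Jensen's inequality. The choice $\Phi=P_r[v_T(\cdot,s+2+r)^2]$ shows that the average defining $w_T(\cdot,r)$ converges in $L^2_{loc}$. The same choice with $\Delta v_T-\kappa$ in place of $v_T$ gives, by \eqref{eq.lap},
$$
\sup_{0\le r\le T/8}\int|\Delta w_T(y,r)-\kappa|^2\,p_{1+r}(o,y)\,dy\to0 .
$$
Since $\partial_rw_T=-\Delta w_T$, it follows that
\begin{equation}\label{eq.wT}
\Delta w_T(\cdot,0)\to\kappa,\qquad w_T(\cdot,t)-w_T(\cdot,0)\to-\kappa t\qquad\mbox{in }L^2_{loc}.
\end{equation}
Finally, we choose $\Phi(z)=\E_o[D_{s+2}^2\mid X_{s+2}=z]$. By \eqref{eq.incr} and the invariance of $p_t$ and $Z_t$,
\begin{equation}\label{eq.wincr}
\limsup_{T\to\infty}\iint\big|w_T(z,t)-w_T(y,0)-Z_t(y,z)\big|^2p_1(o,y)\,p_t(y,z)\,dy\,dz\le\frac{2\delta(t)}{c_0}.
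\end{equation}

(iv) {\it The limit.} By \eqref{eq.wT} and \eqref{eq.wincr} with $t=1$, the function $w_T(z,0)-w_T(y,0)$ is bounded in $L^2(B\times B)$ for every ball $B$, as $T\to\infty$. So $w_T(\cdot,0)$ minus its mean on $K$ converges weakly in $L^2_{loc}$ along a sequence of values of $T$. Call the limit $\kappa F$. Then $\Delta F=1$, so $F$ is smooth. Weak lower semicontinuity in \eqref{eq.wincr} gives, for every $t>0$,
\begin{equation}\label{eq.Fincr}
\E_o\big|\kappa\,(F(X_{t+1})-F(X_1)-t)-Z_{1,t+1}\big|^2\le2\delta(t)/c_0 .
\end{equation}

(v) {\it Conclusion.} By \eqref{eq.Fincr}, for each $t$ we have $P_t(F^2)(y)<\infty$ for almost every $y$. By \eqref{eq.harnack}, $\E_xF(X_r)^2$ is locally bounded in $(x,r)\in M\times(0,\infty)$. So is $\E_x|\nabla F(X_r)|^2$, by \eqref{eq.harnack} in the second variable and the interior estimate $|\nabla F(y)|^2\le C+C\int_{B(y,1)}F^2$. It\^o's formula now gives the martingale property.

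For $x=o$, \eqref{eq.eff} follows from \eqref{eq.Fincr} and \eqref{eq.add}. Using \eqref{eq.add} again,
$$
\E_o|\kappa(F(X_{t+1})-t)-Z_{2,t+1}|^2=o(t).
$$
For $x$ in a compact set, the law of $(X_1,X_t)$ under $\PP_x$ is at most $C$ times the law of $(X_2,X_{t+1})$ under $\PP_o$. Hence $\E_x|\kappa(F(X_t)-t)-Z_{1,t}|^2=o(t)$, and \eqref{eq.add} gives \eqref{eq.eff}.
\end{proof}

From \eqref{eq.eff} and Proposition \ref{prop.V} we get, locally uniformly in $x$,
\begin{equation}\label{eq.var}
\E_x(F(X_t)-t)^2=t/\kappa+o(t).
\end{equation}
The left side is nondecreasing, so it is at most $Ct$ for all $t\ge1$. In particular $F$ satisfies \eqref{eq.massline}. With Corollary \ref{cor.line} this proves the first sentence of Theorem \ref{thm.B}.

\subsection{Entropy and linear rate of escape}

In this subsection $p_s$ stands for $p_s(o,\cdot)$.

\begin{lemma}\label{lem.ent}
As $t\to\infty$,
$$
\int_1^t\!\!\int_M|\nabla\log p_s+2\kappa\nabla F|^2\,p_s\,dy\,ds=H(t)-2\kappa t+o(t).
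$$
\end{lemma}

\begin{proof}
Expand the square. The first term gives $H(t)-H(1)$ by the usual entropy identity, cf. \cite{Kai,Wang}, which is justified by the two-sided Gaussian bounds and the gradient estimate of \cite{LY}. The field $p_s\nabla F$ and its divergence are integrable, so $\int\nabla p_s\cdot\nabla F=-1$ by the divergence theorem on complete manifolds. Thus the cross term gives $-4\kappa(t-1)$. By It\^o's isometry and \eqref{eq.var}, $2\int_1^t\int|\nabla F|^2p_s=t/\kappa+o(t)$. Thus the last term gives $2\kappa t+o(t)$.
\end{proof}

\begin{proposition}\label{prop.occ}
The speed $\ell$ is positive, and for $\rho\ge1$
\begin{equation}\label{eq.occ}
\sup_x\int_{B(o,\rho)}G(x,y)\,dy\le C\rho .
\end{equation}
In particular $M$ is transient, and $Gu_0\in L^1_{loc}$ for $u_0\in L^1$.
\end{proposition}

\begin{proof}
Volumes grow at most exponentially, so $e^{-a\,d(o,\cdot)}$ is integrable for some $a>0$. Jensen's inequality gives $H(t)\le a\,\E_od(o,X_t)+C$. By Lemma \ref{lem.ent}, $\ell\ge2\kappa/a>0$.

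Choose $t_0\ge1$ such that, with $\PP_o$-probability at least $1/2$, we have $d(o,X_t)\ge\ell t/2$ for all $t\ge t_0$. By \eqref{eq.doeblin}, for every $x$,
$$
\PP_x\big(d(g(x)o,X_{t+1})\ge\ell t/2\ \mbox{ for all }t\ge t_0\big)\ge c_0/2 .
$$
So there is $T\le C\rho$ such that a path started in $\overline B(o,\rho)$ has probability at least $c_0/2$ of never visiting this ball from time $T$ on. By the strong Markov property, the expected time spent in the ball is at most $2T/c_0$, from any starting point. This is \eqref{eq.occ}.
\end{proof}

\section{Long-time convergence for general data}\label{sec.conv}

We complete the proof of Theorem \ref{thm.B}. Fix $R>\ell$ and let $B_t=B(o,Rt)$, so that $\PP_x(X_t\in B_t)\to1$.

\subsection{Dirac masses and compactly supported data}

Let $x$ lie in a compact set, let $L\ge1$, and split
$$
G(x,\cdot)=G_L+G_L',\qquad G_L=\int_{|r-t|\le L\sqrt t}p_r(x,\cdot)\,dr=\sqrt t\int_{-L}^Lq_s\,ds .
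$$

(i) {\it The central window.} Put $\xi=(F-t)/\sqrt t$. By \eqref{eq.eff} we have $\zeta=\kappa\xi+o_P(1)$. So $\xi$ converges in law to a normal variable $\xi_\infty$ of variance $1/\kappa$, and \eqref{eq.lan} gives
$$
\frac{\gamma_tG_L}{q_0}=\sqrt{\frac\kappa{2\pi}}\,e^{-\kappa\xi^2/2}\int_{-L}^L\frac{q_s}{q_0}\,ds=\Psi_L(\xi)+o_P(1),
$$
where $\Psi_L(\xi)=\sqrt{\kappa/2\pi}\int_{-L}^Le^{-\kappa(s-\xi)^2/2}\,ds$. The left side is asymptotically uniformly integrable, by \eqref{eq.ui} and convexity. Therefore
\begin{equation}\label{eq.window}
\lim_{t\to\infty}\|\gamma_tG_L-p_t(x,\cdot)\|_1=1-\E\,\Psi_L(\xi_\infty),
\end{equation}
which tends to zero as $L\to\infty$.

(ii) {\it There is no second pulse.} We claim that
\begin{equation}\label{eq.tail}
\int_{B_t}\gamma_tG_L'\,dy=\int_{|r-t|>L\sqrt t}\E_x\big[\gamma_t(X_r)\mathbf 1_{B_t}(X_r)\big]\,dr\le\frac CL+\frac C{\sqrt t}.
\end{equation}
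Since $\gamma_t\le C/\sqrt t$, the times $r\le1$ contribute at most $C/\sqrt t$. For $1\le r\le4t$, one of $|F(X_r)-t|$ and $|F(X_r)-r|$ is at least $|r-t|/2$. By \eqref{eq.var} and Chebyshev's inequality,
$$
\E_x\gamma_t(X_r)\le\frac C{\sqrt t}\Big(e^{-\kappa(r-t)^2/8t}+\frac t{(r-t)^2}\Big).
$$
So these times contribute at most $C/L$.

For the remaining times, let $\tau$ be the first $r\ge4t$ with $F(X_r)\le2t$. Doob's inequality gives
$$
\PP_x(\tau<\infty)\le\sum_{k\ge2}\PP_x\Big(\sup_{1\le r\le2^{k+1}t}|F(X_r)-r|\ge2^{k-1}t\Big)\le\frac Ct .
$$
For $4t\le r<\tau$ we have $\gamma_t(X_r)\le Ct^{-1/2}e^{-\kappa t/2}$. By \eqref{eq.occ}, the expected time spent in $B_t$ is at most $Ct$ from any starting point. Using the strong Markov property at $\tau$, we see that the times $r\ge4t$ contribute at most
$$
Ct^{-1/2}\cdot t\cdot\big(e^{-\kappa t/2}+1/t\big)\le C/\sqrt t .
$$
This proves \eqref{eq.tail}.

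(iii) Letting $t\to\infty$ and then $L\to\infty$ in \eqref{eq.window} and \eqref{eq.tail}, we obtain
\begin{equation}\label{eq.dirac}
\|p_t(x,\cdot)-\mathbf 1_{B_t}\gamma_t\,G(x,\cdot)\|_1\to0 .
\end{equation}
For large $t$ these norms are bounded locally uniformly in $x$, by \eqref{eq.tail} with $L=1$ and $\|\gamma_tG_1\|_1\le C$. Dominated convergence in $x$ gives \eqref{eq.main} for compactly supported $u_0$, with $\Omega_t=B_t$.

\subsection{Integrable data}

We need the following weak-type bound: for $0\le f\in L^1$ and $\eta>0$,
\begin{equation}\label{eq.weak}
\PP_o\big(Gf(X_t)>\eta\,G(o,X_t)\big)\le\|f\|_1/\eta .
\end{equation}
Let $A$ be a compact subset of $\{Gf>\eta\,G(o,\cdot)\}\setminus\{o\}$. Its equilibrium measure $\mu$ is carried by $A$ and satisfies $G\mu\le1$ and $G\mu(o)=\PP_o(X\mbox{ hits }A)$, see \cite{Gri}. Hence
$$
\eta\,\PP_o(X_t\in A)\le\eta\int G(o,y)\,d\mu(y)\le\int Gf\,d\mu=\int f\,G\mu\,dy\le\|f\|_1 ,
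$$
and \eqref{eq.weak} follows by inner regularity. It is also clear that
$$
\PP_o\big(P_tf(X_t)>\eta\,p_t(o,X_t)\big)\le\|f\|_1/\eta .
$$

Now write $u_0$ as a compactly supported function plus a remainder of small norm, and apply these two bounds to the modulus of the remainder. By \eqref{eq.dirac}, $\gamma_tG(o,\cdot)/p_t(o,\cdot)\to1$ in probability under $p_t(o,y)\,dy$. Together with the previous subsection, this shows that
$$
\frac{u(\cdot,t)-\gamma_t\,Gu_0}{p_t(o,\cdot)}\to0\quad\mbox{in probability}.
$$
So there are $\eta_t\to0$ such that the sets $\Omega_t=\{|u(\cdot,t)-\gamma_tGu_0|\le\eta_t\,p_t(o,\cdot)\}$ satisfy $\PP_o(X_t\notin\Omega_t)\to0$. The part of the norm in \eqref{eq.main} that comes from $\Omega_t$ is at most $\eta_t$. For each $x$, \eqref{eq.harnack} and \eqref{eq.delay} give
$$
\PP_x(X_t\notin\Omega_t)\le C_x\big(\PP_o(X_t\notin\Omega_t)+\|p_{t+1}(o,\cdot)-p_t(o,\cdot)\|_1\big)\to0 .
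$$
Thus $\int_{M\setminus\Omega_t}|u(y,t)|\,dy\to0$ by dominated convergence. Theorem \ref{thm.B} is proved. \qed

\section{Manifolds with a mass line}\label{sec.ex}

We prove Theorem \ref{thm.C}. By Corollary \ref{cor.line}, it is enough to find $f$ such that the variables $(f(X_t)-t)/\sqrt t$, $t\ge1$, are tight under $\PP_o$.

\subsection{Homogeneous manifolds}

The identity component $I$ of the isometry group is a Lie group that acts transitively. Let $\Gamma$ be the preimage in $I$ of an Iwasawa subgroup $AN$ of the adjoint group of $I/\mathrm{Rad}\,I$. Then $\Gamma$ is solvable and $I/\Gamma$ is compact, so $M$ is periodic under $\Gamma$.

There is $\phi>0$ with $\Delta\phi=-\lambda_0\phi$, see \cite{Sul}. The function $f_0=-\log\phi$ satisfies $\Delta f_0=\lambda_0+|\nabla f_0|^2\ge\lambda_0$. By the Harnack inequality and interior estimates, $|\nabla^kf_0|\le A_k$ on $M$ for all $k\ge1$. Consider the set of smooth functions $f$, modulo constants, with $\Delta f\ge\lambda_0$ and $|\nabla^kf|\le A_k$ for all $k\ge1$. It is nonempty, convex and compact in $C^\infty_{loc}$, and $\Gamma$ acts on it by affine homeomorphisms. A solvable group is amenable, so there is a fixed point $f$.

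The function $\varphi=\Delta f$ is then $\Gamma$-invariant, and $\langle\varphi\rangle\ge\lambda_0>0$. By It\^o's formula, $f(X_t)-f(o)-\langle\varphi\rangle t$ is the sum of $\int_0^t(\varphi(X_s)-\langle\varphi\rangle)\,ds$ and a martingale of variance at most $2A_1^2t$. The integral has second moment $O(t)$ by \eqref{eq.mix}. So $f/\langle\varphi\rangle$ is the required function, and (a) is proved.

\subsection{Covering manifolds}

Let $\Gamma$ be the deck group. It is finitely generated, and we denote a word length by $|\cdot|$.

(i) {\it Random walks.} After passing to a subgroup of finite index, which is still cocompact, there is a function $\phi:\Gamma\to\re$ with the following two properties. First, multiplying the argument by $k\in\Gamma$, on either side, changes $\phi$ by at most $C|k|$. Second, let $\mu$ be a probability on $\Gamma$ with full support and an exponential moment, and let $k_j$ be the position of the $\mu$-random walk after $j$ steps. Then
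\begin{equation}\label{eq.clt}
(\phi(k_j)-\beta j)/\sqrt j\quad\mbox{is tight for some }\beta>0 .
\end{equation}

In case (c) we take for $\phi$ the displacement of a base point in the hyperbolic space. The measure $\mu$ is non-elementary and non-arithmetic. For such measures with a second moment the escape rate is positive and the displacement satisfies the central limit theorem, with no properness assumption \cite{Choi}.

In case (b), Tits \cite{Tits} provides a subgroup of finite index and a strongly irreducible proximal representation $\pi$ of it, of dimension $m\ge2$ over a local field. We take $\phi=\log\|\pi\|-m^{-1}\log|\det\pi|$. For such representations the top Lyapunov exponent is simple and $\log\|\pi(k_j)\|$ satisfies the central limit theorem \cite{BQ}. Simplicity gives $\beta>0$, and $\log|\det\pi(k_j)|$ is a sum of independent identically distributed variables. So \eqref{eq.clt} holds.

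(ii) {\it Brownian motion.} We use the splitting technique of Nummelin \cite{Num}. Let $D$ be a bounded Borel fundamental domain, and put
$$
a(k)=\tfrac12|D|\inf\{p_1(x,y):x\in D,\ y\in kD\}>0,\qquad\ve=\sum_ka(k)\le\tfrac12 .
$$
A step of the chain $(X_i)_{i\in\mathbb N}$ from a point of $k'D$ can be generated as follows. Toss an independent coin with success probability $\ve$. In case of success, draw $k$ with law $a/\ve$ and move to a uniform point of $k'kD$. Otherwise use the normalized remainder of $p_1$, which is $\Gamma$-equivariant and at most $2p_1$.

Let $\sigma_j$ be the time of the $j$-th success, and let $X_{\sigma_j}\in l_jD$. The point $l_j^{-1}X_{\sigma_j}$ is uniform in $D$ and independent of $l_1,\dots,l_j$. So the increments $l_j^{-1}l_{j+1}$ are independent, with a common law $\mu\ge a$. This law has full support. It has an exponential moment, because the steps have uniform Gaussian tails and $\sigma_{j+1}-\sigma_j$ is geometric. Hence \eqref{eq.clt} holds for $l_j$.

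Put $f=\phi(k)/(\beta\ve)$ on $kD$, so that $|f(y)-f(z)|\le C(1+d(y,z))$. For large $t$ let $j=\lfloor\ve t\rfloor$. Then $(f(X_{\sigma_j})-t)/\sqrt t$ and $(\sigma_j-t)/\sqrt t$ are tight. The expected diameter of the path on $[t-A\sqrt t,t+A\sqrt t]$ is $O(A\sqrt t)$, so $d(X_{\sigma_j},X_t)/\sqrt t$ is tight too. Therefore $(f(X_t)-t)/\sqrt t$ is tight. \qed

\section{The extremal cases}\label{sec.ext}

We prove Theorem \ref{thm.D}. If $\kappa>0$, the inequality $2\kappa\le h$ follows from Lemma \ref{lem.ent}. If $\kappa=0$, it holds because $H$ is nondecreasing.

\begin{proposition}\label{prop.eq}
If $M$ is periodic and $2\kappa=h>0$, then $4\lambda_0\ge h$.
\end{proposition}

\begin{proof}
Put $w=\log p_s(o,\cdot)$ and $Q_s=|\nabla w+2\kappa\nabla F|^2+(\partial_sw)^2$. We have $\int(\partial_sw)^2p_s=V_s(o)/s^2\to0$. By Lemma \ref{lem.ent}, $\int Q_sp_s\to0$ along a sequence $s\to\infty$. For fixed $\rho$, \eqref{eq.harnack} gives
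$$
\int p_{s-1}(o,y)\int_{B(y,\rho)}Q_s\,dz\,dy\le C_\rho\int Q_s\,p_s\,dz .
$$
So along this sequence there are points $y_s$ with $\int_{B(y_s,\rho)}Q_s\to0$.

Let $\psi_0\in C_c^\infty(M)$ with $\|\psi_0\|_2=1$, and put $\psi=\psi_0\circ g(y_s)^{-1}$. We take $\rho$ so large, depending only on $\psi_0$ and $K$, that $\psi$ is supported in $B(y_s,\rho)$. Since $\Delta F=1$ and $\Delta w+|\nabla w|^2=\partial_sw$,
\begin{align*}
\int\nabla(\psi^2)\cdot\nabla w&=-2\kappa\int\nabla(\psi^2)\cdot\nabla F+o(1)=h+o(1),\\
\int\psi^2|\nabla w|^2&=\int\nabla(\psi^2)\cdot\nabla w+\int\psi^2\partial_sw=h+o(1).
\end{align*}
The Cauchy--Schwarz inequality gives $h^2\le4h\,\|\nabla\psi_0\|_2^2$. Since $\psi_0$ is arbitrary, $h\le4\lambda_0$.
\end{proof}

Let now $M$ be the universal cover of a closed manifold. In negative curvature $h>0$, and Ledrappier \cite{L90} proved that $4\lambda_0\le h$, with equality only if all horospheres have the same constant mean curvature. By \cite{FL,BFL,BCG}, this forces $M$ to be symmetric. So Proposition \ref{prop.eq} gives one half of (a).

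Conversely, on a negatively curved symmetric space a Busemann function $b$ has $|\nabla b|=1$ and constant Laplacian $m$, and $h=m^2$ \cite{L90}. Since $P_tb=b+mt$,
$$
mt=\E_o\big[(b(X_t)-b(o)-mt)\,Z_{0,t}\big]\le\sqrt{2t\,V_t(o)} .
$$
Thus $2\kappa\ge m^2=h$, and (a) is proved. In particular $\kappa(\Hn)=(n-1)^2/2$.

Part (b) now follows from $2\kappa\le h$ and Wang's theorem \cite{Wang}: if $\mathrm{Ric}\ge-(n-1)$, then $h\le(n-1)^2$, with equality only for $M=\Hn$. \qed

\section{Comments and problems}\label{sec.comm}

\noindent$\bullet$ A normal cover of a closed manifold has $h=0$ exactly when all its bounded harmonic functions are constant \cite{Kai}. Such a cover has $\kappa=0$, and so it has no mass line. We do not know whether $h>0$, or even $\lambda_0>0$, always implies $\kappa>0$. Theorem \ref{thm.C} proves this only for the classes listed there.

\medskip
\noindent$\bullet$ Formula \eqref{eq.main} accounts for the negative result of \cite{Vaz}. Where the mass is, $u(y,t)/p_t(o,y)$ is close to $Gu_0(y)/G(o,y)$. In $\Hn$, for compactly supported data, this ratio tends at infinity to the integral of $u_0$ against the Poisson kernel. That limit is constant for radial data and is not constant for a displaced Dirac mass.

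\medskip
\noindent$\bullet$ The cut-off in \eqref{eq.main} appears because $F$ is controlled only in mean. It would be interesting to know when $F$ can be chosen Lipschitz.

\medskip
\noindent$\bullet$ The proof rests on subadditivity and gives no rate in \eqref{eq.concave} or \eqref{eq.main}. A first step towards rates would be to bound $\delta(t)$ for particular groups.

\end{document}
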